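\documentclass{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Bas}{\mathrm{Bas}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\pp}{\mathsf p}
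\newcommand{\qq}{\mathsf q}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\rk}{rk}

\title[Sheaves on the integral stack of $L$-parameters]{The Kottwitz stratification of coherent sheaves on the integral stack of $L$-parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that coherent sheaves on the stack of $L$-parameters over $\Z[1/p]$, $\Z_\ell$ or $\ov{\mathbb F}_\ell$ admit two mutually dual semiorthogonal decompositions indexed by the Kottwitz set, as the integral categorical local Langlands conjecture predicts. The quasi-split group and the prime $\ell\neq p$ are arbitrary. The decompositions commute with reduction modulo $\ell$ and restrict to sheaves with nilpotent singular support. We also show that the weight components of spectral constant terms are coherent over these rings.
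\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $G$ be a quasi-split connected reductive group over a non-archimedean local field $F$ of residue characteristic $p$. Congruences between smooth representations of $G(F)$ are expected to be governed by the stack $\Par_G$ of $L$-parameters, which has a model over $\Z[1/p]$ \cite{DHKM,FS,Zhu20}. Fargues and Scholze \cite{FS} make this precise by conjecturing, for suitable $\Z_\ell$-algebras $\Lambda$, an equivalence
\begin{equation}\label{eq:FS}
D(\Bun_G,\Lambda)^\omega\simeq\Coh_\Nilp(\Par_G).
\end{equation}
Here $\Coh$ consists of bounded complexes with coherent cohomology and quasi-compact support, and the subscript imposes nilpotent singular support. Zhu's form of the conjecture \cite{Zhu20,Zhu25} involves all of $\Coh(\Par_G)$.

The Harder--Narasimhan strata of $\Bun_G$ are indexed by the Kottwitz set $B(G)$. They give the left-hand side of \eqref{eq:FS} the following structure (see \cite{FS,HHS,GHILZ}).
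\begin{itemize}
\item Every $b\in B(G)$ determines two fully faithful functors $i_{b\sharp}$ and $i_{b!}$, defined on representations of a group $G_b(F)$. Up to normalization, both are Eisenstein series from a basic stratum for a Levi subgroup.
\item The images of the $i_{b\sharp}$ form a semiorthogonal decomposition, and so do the images of the $i_{b!}$, in the opposite order.
\item The two decompositions are dual: the right adjoint of $i_{b\sharp}$ is a left inverse of $i_{b!}$, and it kills the image of $i_{b'!}$ for $b'\neq b$.
\end{itemize}
Whether the right-hand side has this structure is a question about $\Par_G$ alone. Over an algebraically closed field of characteristic $0$, the two decompositions were constructed by Bertoloni Meli and Koshikawa \cite{BMK}; see also \cite{BPT}. To our knowledge the question has remained open for integral and modular coefficients. We settle it in this paper.

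Let $\Lambda$ be any regular noetherian $\Z[1/p]$-algebra of finite Krull dimension. A parabolic subgroup $P\subset G$ with Levi quotient $M$ gives a correspondence
\[
\Par_M\xleftarrow{\ \qq\ }\Par_P\xrightarrow{\ \pp\ }\Par_G
\]
of derived stacks over $\Lambda$, and hence adjoint functors $\Eis_P=\pp_*\qq^*$ and $\CT_P=\qq_*\pp^!$. A superscript $\chi\in X^*(Z(\wh M)^\Gamma)$ denotes the summand of central weight $\chi$. An element $b\in B(G)$ amounts to a standard parabolic $P_b$, with Levi $M_b$, together with a strictly $P_b$-dominant weight $\chi_b$ (\S\ref{ss:Kottwitz}). We take the next definition from \cite{BMK}, with $\Lambda$ in place of their coefficient field.

\begin{definition}\label{def:basic}
A sheaf $\mc F\in\Coh(\Par_G)$ is \emph{basic} if $\CT_P^\chi\mc F=0$ whenever $P$ is a proper standard parabolic and $\chi$ is strictly $P$-dominant. Basic sheaves form a full subcategory $\Bas(\Par_G)$. For $b\in B(G)$, put $\Bas_b=\Bas(\Par_{M_b})^{\chi_b}$, and let
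\[
i_{b\sharp},\ i_{b!}\colon\Bas_b\to\Coh(\Par_G)
\]
be the restrictions of $\Eis_{P_b}$ and $\Eis_{P_b^\op}$ respectively.
\end{definition}

\begin{theorem}\label{thm:A}
For every $G$ and $\Lambda$ as above:
\begin{enumerate}
\item The functors $i_{b\sharp}$ and $i_{b!}$ are fully faithful.
\item The images of the $i_{b\sharp}$ form a semiorthogonal decomposition of $\Coh(\Par_G)$. That is, every object is a finite iterated extension of objects $i_{b\sharp}\mc G$, and $\Hom(i_{b\sharp}\mc G,i_{b'\sharp}\mc G')=0$ unless $b\le b'$.
\item The images of the $i_{b!}$ form a semiorthogonal decomposition for the opposite order.
\item We have $\Hom(i_{b\sharp}\mc G,i_{b'!}\mc G')=0$ for $b\ne b'$, and there is a natural isomorphism $\Hom(i_{b\sharp}\mc G,i_{b!}\mc G')\simeq\Hom(\mc G,\mc G')$.
\end{enumerate}
\end{theorem}

With integral coefficients, the conjecture makes two further demands on these decompositions, and both are met.

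\begin{theorem}\label{thm:B}
The decompositions of Theorem \ref{thm:A} have the following properties.
\begin{enumerate}
\item They restrict to semiorthogonal decompositions of $\Coh_\Nilp(\Par_G)$, with pieces $\Bas_b\cap\Coh_\Nilp(\Par_{M_b})$.
\item They commute with $-\otimes_\Lambda\Lambda'$ for any map of coefficient rings, for example $\Z_\ell\to\ov{\mathbb F}_\ell$.
\end{enumerate}
\end{theorem}

Both theorems rest on a finiteness statement for constant terms.

\begin{theorem}\label{thm:C}
Let $\mc F\in\Coh(\Par_G)$. Then $\CT_P^\chi\mc F$ is coherent for all $P$ and $\chi$, and $\CT_{P_b}^{\chi_b}\mc F=0$ for all but finitely many $b\in B(G)$.
\end{theorem}

\subsection{Some perspectives}

\subsubsection{Characteristic zero}
Decompositions of quotient stacks by weight conditions and parabolic induction go back to \v Spenko--Van den Bergh \cite{SVdB}. They were extended to derived stacks by P\u adurariu--Toda \cite{PT}, Bu--P\u adurariu--Toda \cite{BPT} and Toda \cite{Toda}. For $\Par_G$ in characteristic $0$, parts (1)--(3) of Theorem \ref{thm:A} are proved in \cite{BMK}, where it is noted that they can essentially also be derived from \cite{BPT}. In that setting Theorem \ref{thm:C} is due to Hansen--Mann \cite[Theorem 3.7.1]{HM}.

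The existing constructions use local models and the complete reducibility of representations, and \cite{BMK} also uses $\mc D$-modules and Lusztig's cuspidal local systems. Modulo $\ell$, the stabilizer of a closed point need not be linearly reductive, and parameters are not described by Weil--Deligne pairs. Our argument uses linear reductivity only for diagonalizable groups.

\subsubsection{Positive characteristic}
An early relative of Theorem \ref{thm:A} is Bezrukavnikov's quasi-exceptional set on the nilpotent cone \cite{Bez}, which Achar extended to good characteristic \cite{Ach}. Zhu \cite{Zhu25} constructs a fully faithful unipotent Langlands functor with modular coefficients, under assumptions on $\ell$. Our results apply to every connected component of $\Par_G$ and every $\ell\ne p$.

\subsubsection{What is not proved}
We work only on the spectral side, and we do not identify $\Bas_b$ with a category of representations of $G_b(F)$. We also make no claim about an integral version of the finer decomposition by cuspidal support in \cite{BMK}.

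\subsection{Idea of the proofs}
We embed each quasi-compact piece of $\Par_G$ in a smooth stack $Y/\wh G$. To a coherent sheaf $\mc F$, a point $x$ and a cocharacter $\lambda$ fixing $x$, we attach a \emph{height}. It is the largest $\lambda$-weight in the fiber of $\mc F$ at $x$, computed on $Y$, minus a Koszul correction. Weights are measured on a smooth ambient stack in the same way in \cite{PT}.

The largest height for a given $\lambda$ turns out to be the largest $\lambda$-weight of the corresponding constant term. On the other hand, a fiber of an Eisenstein series is the cohomology of a perfect complex on a flag variety. Its weights can therefore be bounded by local cohomology along Bruhat cells, as in \cite{Tel,HL}. The correction terms cancel because the Weil group has Euler characteristic $0$. The resulting estimate replaces the spectral geometric lemma of \cite{GLC,HM,BMK}. That a weight argument should apply directly on $\Par_G$ is anticipated, in characteristic $0$, in \cite{BMK}.

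The decomposition is then obtained as in the Langlands classification \cite{Lan}. We choose an extremal nonzero constant term, show that it is basic, and remove its Eisenstein series.

\subsection{Guide for the reader}
Part \ref{p:prelim} collects elementary lemmas. Part \ref{p:moduli} describes $\Par_G$ and proves Theorem \ref{thm:C}. Part \ref{p:basic} contains the main estimate (\S\ref{s:geom}) and the proofs of Theorems \ref{thm:A} and \ref{thm:B} (\S\ref{s:SOD}).

\part{Preliminaries}\label{p:prelim}

\section{Notation}

Tensor products, fiber products and functors are derived; this includes $\Hom$. A geometric point takes values in an algebraically closed field $k$ over $\Lambda$. We write $\QCoh^+$ for bounded below quasi-coherent complexes.

We use Grothendieck duality on $\QCoh^+$ in the following standard form (see \cite[\S9]{Zhu25}). The functors $f^!$ are compatible with composition, and $f^!$ is right adjoint to $f_*$ if $f$ is proper and schematic. If $f$ is a composite of smooth maps and base changes of regular immersions, then $f^!=f^*\otimes\omega_f$, where $\omega_f$ is the graded determinant of the cotangent complex.

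\subsection{Recollections on dual groups}
Let $(\wh G,\wh B,\wh T)$ be the pinned dual group over $\Lambda$. Let $W$ be its Weyl group and $\Gamma$ a finite quotient of the Weil group through which the action on $\wh G$ factors. Fix a $W\rtimes\Gamma$-invariant inner product on $X^*(\wh T)_{\mathbb R}$. We write $\nu\le\nu'$ if $\nu'-\nu$ is a non-negative combination of positive roots, or equivalently if $\langle\lambda,\nu'-\nu\rangle\ge0$ for every dominant cocharacter $\lambda$.

A cocharacter $\lambda\in X_*(\wh T)^\Gamma$ defines a $\Gamma$-stable parabolic subgroup $\wh P_\lambda=\wh M\wh U$, where $\wh M$ is the centralizer of $\lambda$ and $\operatorname{Lie}\wh U$ has positive weights. All parabolics below have this form, and the standard ones are those with $\lambda$ dominant. The corresponding subgroups of $G$ are denoted by $P\supset M$. The Lie algebras of $\wh G,\wh P,\wh M,\wh U$ are $\mf g,\mf p,\mf m,\mf u$.

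\subsection{The Kottwitz set}\label{ss:Kottwitz}
For $\chi\in X^*(Z(\wh M)^\Gamma)$, let $\ov\chi\in X^*(\wh M)_\Q^\Gamma\subset X^*(\wh T)_\Q$ be the unique element with the same image as $\chi$ in $X^*(Z(\wh M)^\Gamma)_\Q$. We call $\chi$ \emph{strictly $P$-dominant} if $\langle\alpha^\vee,\ov\chi\rangle>0$ for all roots $\alpha$ in $\mf u$.

By \cite[Proposition 5.6]{Kot85} and \cite[\S5.1]{Kot97}, the set $B(G)$ is in bijection with the pairs $(P_b,\chi_b)$ in which $P_b$ is standard and $\chi_b$ is strictly $P_b$-dominant. The Newton point of $b$ is $\nu_b=\ov{\chi}_b$, and its Kottwitz invariant is $\kappa(b)=\chi_b|_{Z(\wh G)^\Gamma}$. These two invariants determine $b$ \cite[\S4.13]{Kot97}. We write $b\le b'$ if $\kappa(b)=\kappa(b')$ and $\nu_b\le\nu_{b'}$. Since $\nu_b$ is dominant, $b<b'$ implies $|\nu_b|<|\nu_{b'}|$.

The first part of the next lemma is Langlands' combinatorial lemma \cite{Lan}.

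\begin{lemma}\label{lem:Langlands}\leavevmode
\begin{enumerate}
\item Let $P$ be standard and $\chi\in X^*(Z(\wh M)^\Gamma)$. There is $b\in B(G)$ such that $P_b\supset P$, the weight $\chi_b$ is the restriction of $\chi$, and $\ov\chi\le\nu_b$.
\item Let $b\in B(G)$, and let $\nu\in X^*(\wh T)^\Gamma_\Q$ be dominant. If $\langle\lambda,\nu_b\rangle\le\langle\lambda,\nu\rangle$ for all $\lambda\in X_*(\wh T)^\Gamma$ with $\wh P_\lambda=\wh P_b$, then $\nu_b\le\nu$.
\item Given $\lambda$, $\kappa$ and $m$, only finitely many $b$ satisfy $\wh P_b=\wh P_\lambda$, $\kappa(b)=\kappa$ and $\langle\lambda,\nu_b\rangle\le m$. In particular, each set $\{b'\mid b'\le b\}$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
For standard $M$, the Weyl group $W_M$ permutes the roots in $\mf u$, so averaging over $W_M$ preserves dominance.

(1) Let $\nu$ be the dominant vector nearest to $\ov\chi$. Averaging over $W_M\rtimes\Gamma$ does not increase the distance to $\ov\chi$, so $\nu$ is fixed by this group. By minimality, $\nu-\ov\chi$ is a non-negative combination of simple roots orthogonal to $\nu$. Let $\wh M_b\supset\wh M$ be the standard Levi subgroup whose roots are those orthogonal to $\nu$, and let $\chi_b$ be the restriction of $\chi$. Then $\ov\chi_b=\nu$, as required.

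(2) Let $\lambda$ be any dominant cocharacter, and let $\lambda'$ be its average over $W_{M_b}\rtimes\Gamma$. By continuity the hypothesis applies to $\lambda'$. Hence
$\langle\lambda,\nu_b\rangle=\langle\lambda',\nu_b\rangle\le\langle\lambda',\nu\rangle\le\langle\lambda,\nu\rangle$.

(3) The vector $\nu_b-\ov\kappa$ lies in the closed cone of dominant $W_{M_b}$-fixed vectors in the span of the roots. The functional $\lambda$ is positive on this cone away from $0$, so $\nu_b$ is bounded. Finally, the map $\chi\mapsto\ov\chi$ has finite kernel and discrete image.
\end{proof}

\section{Weights of equivariant complexes}

\subsection{Graded modules}
For a graded complex $V$, let $\tp(V)$ be the supremum of the weights occurring in its cohomology, with $\tp(0)=-\infty$. For a finite-dimensional graded vector space $V$, let $n(V)$ be the sum of the absolute values of its negative weights. The function $n$ is additive, and $\tp(\bigwedge^\bullet V^\vee)=n(V)$.

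\begin{lemma}\label{lem:Nakayama}
Let $R^+$ be a classical noetherian ring graded in weights $\le0$, with weight zero part $R^0$. Let $\mc P$ be a graded perfect $R^+$-module. Then each weight space of $\mc P$ is coherent over $R^0$, and
\[
\tp(\mc P)=\max_x\tp(\mc P\otimes_{R^+}k(x))<\infty,
\]
where $x$ runs over the geometric points of $\Spec R^0\subset\Spec R^+$.
\end{lemma}

\begin{proof}
Coherence and the bound $\tp(\mc P)<\infty$ follow from finite generation. The kernel of $R^+\to R^0$ has a free resolution with generators of negative weight. Hence $\mc P\to\mc P\otimes_{R^+}R^0$ is an isomorphism in weights $\ge\tp(\mc P)$. It remains to note that a nonzero coherent complex has a nonzero geometric fiber.
\end{proof}

\subsection{Flag varieties}
The following estimate is the one behind Teleman's quantization theorem \cite{Tel}. We include its proof, which works in every characteristic.

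\begin{lemma}\label{lem:flag}
Let $\Gm$ act on $X=(\wh G/\wh P)_k$ through a cocharacter of $\wh G_k$, and let $\mc K$ be an equivariant perfect complex on $X$. Then
\[
\tp\Gamma(X,\mc K)\le\max_{y\in X^{\Gm}(k)}\bigl(\tp(\mc K\otimes k(y))-n(T_yX)\bigr).
\]
\end{lemma}

\begin{proof}
The attracting sets $X_i^+$ of the fixed components $X_i$ are the orbits of a parabolic subgroup. They form a finite stratification by smooth subvarieties, and the maps $X_i^+\to X_i$ are affine. Thus $\Gamma(X,\mc K)$ is an iterated extension of the local cohomology complexes along the $X_i^+$.

Let $N$ be the normal bundle of $X_i^+$. Filtering by the order of pole exhibits the $i$-th local cohomology complex as a filtered colimit of iterated extensions of shifts of
\[
\Gamma\bigl(X_i^+,\mc K\otimes\det N\otimes(\Sym^aN^\vee)^\vee\bigr),\qquad a\ge0.
\]
For $y\in X_i(k)$, the fiber $N_y$ is the negative part of $T_yX$. Now apply Lemma \ref{lem:Nakayama} over an affine cover of $X_i$, noting that closed points suffice there.
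\end{proof}

\part{The integral stack of $L$-parameters}\label{p:moduli}

\section{Presentation by smooth schemes}

\subsection{Schemes of cocycles}
We recall the construction from \cite{DHKM}, \cite[\S VIII.1]{FS} and \cite[\S3]{Zhu20}. Discretize the tame inertia of the Weil group, and divide by a sufficiently small open subgroup of wild inertia that is normal in the Weil group. This gives a discrete group $\Delta$ surjecting onto $\Gamma$, with an exact sequence
\[
1\to\Pi\to\Delta\to\langle s,\sigma\mid\sigma s\sigma^{-1}=s^q\rangle\to1.
\]
Here $\Pi$ is a finite $p$-group and $q$ is the cardinality of the residue field. The stack $\Par_G$ is the increasing union of the open and closed substacks $Z^1(\Delta,\wh G)/\wh G$. Over $\Z_\ell$ it does not depend on the discretization. All our functors respect these substacks, so we fix $\Delta$ from now on.

Lift $s$ and $\sigma$ to $\Delta$, and let $\widetilde\Delta=\Pi\rtimes\langle s,\sigma\rangle$ be the semidirect product with the free group on the lifts. The kernel of $\widetilde\Delta\to\Delta$ is normally generated by a single element $r\in\sigma s\sigma^{-1}s^{-q}\,\Pi$. This element centralizes $\Pi$, because $\Pi$ embeds in $\Delta$.

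Let $K$ be a smooth affine $\Lambda$-group with an action of $\Delta$, and let $\mf k$ be its Lie algebra. Consider the classical affine schemes of cocycles
\[
Y_K=Z^1(\widetilde\Delta,K),\qquad C_K=Z^1(\Pi\times r^\Z,K),\qquad S_K=Z^1(\Pi,K).
\]
Restriction gives maps $Y_K\to C_K\to S_K$, and inflation gives a closed immersion $S_K\to C_K$. The group $\Pi$ acts on $\mf k\otimes\mc O_{S_K}$ through the universal cocycle. Averaging over $\Pi$ shows that
\[
E_K=(\mf k\otimes\mc O_{S_K})^\Pi
\]
is a $K$-equivariant direct summand. We denote its pullbacks by the same symbol.

\begin{lemma}\label{lem:smooth}
The schemes $Y_K$, $C_K$ and $S_K$ are smooth over $\Lambda$, and a smooth equivariant homomorphism $K\to K'$ induces smooth maps between them. The normal bundle of $S_K$ in $C_K$ is $E_K$. There is a $K$-equivariant exact sequence, natural in $K$,
\begin{equation}\label{eq:tangent}
0\to E_K^{\oplus2}\to T_{Y_K}\to(\mf k\otimes\mc O)/E_K\to0.
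\end{equation}
\end{lemma}

\begin{proof}
Each of the three groups is an extension of a free group by $\Pi$. Its second cohomology therefore vanishes on all $\Z[1/p]$-modules. The obstructions to lifting cocycles along square-zero extensions lie in such groups, which proves the smoothness assertions.

The tangent spaces are the spaces of cocycles with values in $\mf k$. When $r$ acts trivially, $Z^1(\Pi\times r^\Z,\mf k)=Z^1(\Pi,\mf k)\oplus\mf k^\Pi$, which identifies the normal bundle. Every cocycle of $\Pi$ is a coboundary, so $Z^1(\widetilde\Delta,\mf k)$ surjects onto $Z^1(\Pi,\mf k)=\mf k/\mf k^\Pi$. The kernel consists of the cocycles of the free group with values in $\mf k^\Pi$.
\end{proof}

Define the derived affine scheme
\[
Z_K=Y_K\times_{C_K}S_K.
\]
The presentation complex of $\langle s,\sigma\mid\sigma s\sigma^{-1}=s^q\rangle$ is aspherical, so $B\Delta$ is the homotopy pushout of $B\widetilde\Delta\leftarrow B\Pi\times S^1\to B\Pi$. Hence $Z_K$ is the derived scheme of cocycles of $\Delta$ used in \cite{Zhu20}. For $K=\wh G$ it is the classical scheme $Z^1(\Delta,\wh G)$, since the latter is flat of relative dimension $\dim\wh G$ \cite[Theorem 4.1]{DHKM}. We drop hats in subscripts and write
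\[
\Par_G=Z_G/\wh G,\qquad\Par_P=Z_P/\wh P,\qquad\Par_M=Z_M/\wh M.
\]

By \eqref{eq:tangent} we have $\det T_{Y_K}=\det\mf k\otimes\det E_K$. Therefore
\begin{equation}\label{eq:omega}
\omega_{Z_K/\Lambda}\simeq\mc O\otimes(\det\mf k)^{-1}[\dim K],\qquad\omega_{(Z_K/K)/\Lambda}\simeq\mc O.
\end{equation}

\subsection{Attracting loci}\label{ss:attract}
Fix $\lambda\in X_*(\wh T)^\Gamma$ and put $\wh P=\wh P_\lambda$. The cocharacter $\lambda$ acts on cocycles by conjugating their values. Thus, for $X\in\{Y,C,S\}$, the schemes $X_P$ and $X_M$ are the attracting locus and the fixed locus of $\lambda$ in $X_G$.

Let $R,R^+,R^0$ be the coordinate rings of $Y_G,Y_P,Y_M$, and let $A,A^+,A^0,A^-$ be those of $Z_G,Z_P,Z_M,Z_{P^\op}$. All of them are graded by $\lambda$. On $S_P$ we put
\[
\mc E=E_G/E_P.
\]
This is a graded direct summand of $(\mf g/\mf p)\otimes\mc O$, and the weights of $\mf g/\mf p$ are negative.

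\begin{lemma}\label{lem:attract}\leavevmode
\begin{enumerate}
\item The rings $R^+$ and $A^+$ have weights $\le0$. Their weight zero parts are $R^0$ and $A^0$.
\item The normal bundle $N$ of $Y_P$ in $Y_G$ is an extension of $((\mf g/\mf p)\otimes\mc O)/\mc E$ by $\mc E^{\oplus2}$.
\item As a graded $A$-module, the fiber of $A\otimes_RR^+\to A^+$ is a finite iterated extension of the modules $A^+\otimes\bigwedge^a\mc E^\vee[a]$ with $a\ge1$.
\item Put $C^\flat=C_P\times_{C_M}S_M$. The map $Z_P\to Y_P\times_{Y_M}Z_M$ is a base change of the regular immersion $S_P\to C^\flat$, whose normal bundle is $\ker(E_P\to E_M)$.
\item We have $A^+\otimes_AA^-\simeq A^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for the three smooth schemes, and it passes to their fiber product by the bar resolution. Part (2) follows from \eqref{eq:tangent}.

For (3), write
\[
A\otimes_RR^+=R^+\otimes_{\mc O(C_P)}\bigl(\mc O(C_P)\otimes_{\mc O(C_G)}\mc O(S_G)\bigr).
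\]
The smooth subschemes $C_P$ and $S_G$ of $C_G$ meet in the smooth scheme $S_P$, with excess bundle $\mc E$. The ring in parentheses therefore has homotopy groups $\bigwedge^a\mc E^\vee$, and its Postnikov filtration gives the claim.

In (4), the scheme $C^\flat$ is smooth by Lemma \ref{lem:smooth}, and its normal bundle in $C_P$ is $E_M$. The claim follows because $Y_P\times_{Y_M}Z_M=Y_P\times_{C_P}C^\flat$.

For (5), observe that $X_P$ and $X_{P^\op}$ meet transversally in $X_M$ for each $X\in\{Y,C,S\}$, and that fiber products commute with each other.
\end{proof}

\section{Eisenstein series and constant terms}

\subsection{Formal properties}
Keep the notation of \S\ref{ss:attract}. The map $\pp$ factors as
\[
Z_P/\wh P\xrightarrow{\ j\ }Z_G/\wh P\xrightarrow{\ \pi\ }Z_G/\wh G,
\]
where $j$ is a closed immersion and $\pi$ is a $\wh G/\wh P$-bundle. The map $\qq$ has finite Tor amplitude by Lemma \ref{lem:attract}(4). Hence $\Eis_P$ preserves $\Coh$ and $\QCoh^+$, and $\CT_P$ is its right adjoint on $\QCoh^+$. Both functors preserve $Z(\wh G)^\Gamma$-weights.

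Put $\delta=\det(\mf g/\mf p)^{-1}[\dim\wh G/\wh P]$. On underlying modules we have
\begin{equation}\label{eq:CT}
\CT_P\mc F=\Gamma(\wh U,J(\mc F)),\qquad J(\mc F)\coloneqq\Hom_A(A^+,\mc F)\otimes\delta,
\end{equation}
where $\Gamma(\wh U,-)$ denotes derived invariants. The functor $J$ is defined on all bounded below graded $A$-modules.

By \eqref{eq:omega}, the functor $\mathbb D=\mc{H}om(-,\mc O)$ is Grothendieck--Serre duality. In particular it is an anti-equivalence of $\Coh(\Par_G)$.

\begin{lemma}\label{lem:formal}\leavevmode
\begin{enumerate}
\item If $P\subset Q$ are parabolics and $Q$ has Levi $L$, then $\CT_P\simeq\CT_{P\cap L}\circ\CT_Q$.
\item On coherent sheaves, $\mathbb D\circ\Eis_P\simeq\Eis_P\circ\mathbb D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Par_P=\Par_Q\times_{\Par_L}\Par_{P\cap L}$, as one checks on $Y$, $C$ and $S$ using Lemma \ref{lem:smooth}. Base change gives the transitivity of Eisenstein series, and (1) follows by taking right adjoints. For (2), the functor $\pp_*$ commutes with $\mathbb D$ because $\pp^!\mc O\simeq\mc O$ by \eqref{eq:omega}. The functor $\qq^*$ commutes with $\mathbb D$ because it has finite Tor amplitude.
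\end{proof}

\subsection{Heights}
Since $Y_G$ is regular, a coherent $A$-module is perfect over $R$.

\begin{definition}
A \emph{graded point} of $\Par_G$ is a pair $(x,\lambda)$ consisting of a geometric point $x\in Z_G(k)$ and a cocharacter $\lambda$ of $\wh G_k$ fixing $x$. The \emph{height} of $\mc F\in\Coh(\Par_G)$ at $(x,\lambda)$ is
\[
h(\mc F;x,\lambda)=\tp(\mc F\otimes_Rk(x))-n(E_{G,x}),
\]
with weights taken with respect to $\lambda$. For $\lambda\in X_*(\wh T)^\Gamma$, we use the same formula for any $\lambda$-graded coherent $A$-module.
\end{definition}

For example, $A\otimes_Rk(x)$ has homology $\bigwedge^\bullet E_{G,x}^\vee$, so $\mc O$ has height $0$ everywhere.

Heights of equivariant sheaves are invariant under conjugation of $(x,\lambda)$. We may therefore replace $\lambda$ by its dominant conjugate $\lambda^\dom\in X_*(\wh T)$. This cocharacter is fixed by $\Gamma$: its $\Gamma$-translates are dominant, and they are conjugate to it because it fixes a cocycle.

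\begin{proposition}\label{prop:J}
Let $\lambda\in X_*(\wh T)^\Gamma$ and $\wh P=\wh P_\lambda$. Let $\mc F$ be a $\lambda$-graded coherent $A$-module, and let $m$ be the supremum of $h(\mc F;x,\lambda)$ over the geometric points $x$ of $Z_M$.
\begin{enumerate}
\item We have $\tp J(\mc F)=m<\infty$, and each weight space of $J(\mc F)$ is coherent over $A^0$.
\item The natural map $J(\mc F)\to\Hom_R(R^+,\mc F)\otimes\delta$ is an isomorphism in weights $\ge m$, and its target also has top weight $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $J\to J'$ for the map in (2). By Lemma \ref{lem:attract}(2),
\[
J'\simeq\mc F\otimes_RR^+\otimes\det\mc E\,[-\rk\mc E].
\]
At a $\lambda$-fixed point $x$, the line $\det\mc E$ has weight $-n(E_{G,x})$. By Lemma \ref{lem:Nakayama}, the weight spaces of $J'$ are coherent and $\tp J'=m<\infty$.

Next, $J'=\Hom_A(A\otimes_RR^+,\mc F)\otimes\delta$. By Lemma \ref{lem:attract}(3), the fiber of $J\to J'$ is a finite iterated extension of the complexes $J\otimes\bigwedge^a\mc E[-a-1]$ with $a\ge1$. Each of these is a direct summand of
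\[
J\otimes_\Lambda\textstyle\bigwedge^a(\mf g/\mf p)[-a-1].
\]
So the weight $w$ part of the fiber is built from finitely many weight spaces $J_{w'}$ with $w'>w$, each moved up by at least two cohomological degrees.

The complex $J$ is bounded below. Ascending induction on the cohomological degree thus shows that $J_w=0$ for $w>m$. It follows that $J_m\simeq J'_m$. Descending induction on $w$ then shows that every $J_w$ is coherent.
\end{proof}

\begin{lemma}\label{lem:U}
Let $\mc N\in\QCoh^+(\Par_P)$ have $\lambda$-weights $\le m$. As an $A^0$-module, each weight space of $\qq_*\mc N$ is a finite iterated extension of shifts of weight spaces of $\mc N$. Moreover, the map $\qq_*\mc N\to\mc N$ is an isomorphism in weights $\ge m$.
\end{lemma}

\begin{proof}
The complex $\Gamma(\wh U,\mc N)$ is computed by the cobar construction, whose terms are $\mc N\otimes I^{\otimes a}$ for the augmentation ideal $I\subset\mc O(\wh U)$. The weights of $I$ are negative, and its weight spaces are finite free over $\Lambda$. Only the terms with $a\le m-w$ contribute to weight $w$.
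\end{proof}

\begin{corollary}\label{cor:CT}
Let $\mc F\in\Coh(\Par_G)$ and $\wh P=\wh P_\lambda$. Each $\lambda$-weight space of $\CT_P\mc F$ is coherent, and
\[
\tp\CT_P\mc F=\max_xh(\mc F;x,\lambda)<\infty.
\]
\end{corollary}

\begin{proof}
Combine \eqref{eq:CT}, Proposition \ref{prop:J} and Lemma \ref{lem:U}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The sheaf $\CT_P^\chi\mc F$ is a summand of a $\lambda$-weight space of $\CT_P\mc F$, so it is coherent. There are finitely many standard parabolics, and $\mc F$ has finitely many central weights. The second assertion therefore follows from Corollary \ref{cor:CT} and Lemma \ref{lem:Langlands}(3).
\end{proof}

\part{Basic coherent sheaves}\label{p:basic}

\section{First properties}

\subsection{Exponents}
Write $\CT_b=\CT_{P_b}^{\chi_b}$. The \emph{exponents} of $\mc F\in\Coh(\Par_G)$ are the elements of the finite set
\[
\Exp(\mc F)=\{b\in B(G)\mid\CT_b\mc F\ne0\}.
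\]
For $P_b=G$, the functor $\CT_b$ is the projection to a central weight. Hence $\Exp(\mc F)$ is empty only if $\mc F=0$. By Lemma \ref{lem:Langlands}(1) and Lemma \ref{lem:formal}(1), for standard $P$ we have
\begin{equation}\label{eq:exp}
\CT_P^\chi\mc F\ne0\quad\Longrightarrow\quad\ov\chi\le\nu_b\ \text{ for some }b\in\Exp(\mc F).
\end{equation}

\begin{proposition}\label{prop:criterion}
Let $\mc F\in\Coh(\Par_G)$, and let $\nu\in X^*(\wh T)_\Q^\Gamma$ be dominant. Then the following conditions are equivalent.
\begin{enumerate}
\item Every $b\in\Exp(\mc F)$ satisfies $\nu_b\le\nu$.
\item Every graded point satisfies $h(\mc F;x,\lambda)\le\langle\lambda^\dom,\nu\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary \ref{cor:CT}, condition (2) says that $\langle\lambda,\ov\chi\rangle\le\langle\lambda,\nu\rangle$ whenever $\lambda\in X_*(\wh T)^\Gamma$ is dominant and $\CT_{P_\lambda}^\chi\mc F\ne0$. So (1) implies (2) by \eqref{eq:exp}, and (2) implies (1) by Lemma \ref{lem:Langlands}(2).
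\end{proof}

\subsection{A pointwise description of basic sheaves}

\begin{corollary}\label{cor:basic}
A sheaf $\mc F\in\Coh(\Par_G)^\chi$ is basic if and only if $h(\mc F;x,\lambda)\le\langle\lambda,\ov\chi\rangle$ at every graded point. Moreover, $\mathbb D$ exchanges $\Bas(\Par_G)^\chi$ and $\Bas(\Par_G)^{-\chi}$.
\end{corollary}

\begin{proof}
For the first claim, apply Proposition \ref{prop:criterion} with $\nu=\ov\chi$. Here $\ov\chi$ is a rational character of $\wh G$, and for $\kappa(b)=\chi$ we have $\nu_b\le\ov\chi$ exactly when $P_b=G$.

For the second claim, duality for $Z_G\to Y_G$ gives
\[
\mathbb D\mc F\simeq\Hom_R(\mc F,R)\otimes(\det E_G)^{-1}[\rk E_G].
\]
The $\lambda$-weight of $\det E_{G,x}$ is $n_{\lambda^{-1}}(E_{G,x})-n_\lambda(E_{G,x})$, where the subscript indicates the grading. Thus $h(\mathbb D\mc F;x,\lambda)=h(\mc F;x,\lambda^{-1})$, and the first claim applies.
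\end{proof}

\section{A geometric lemma for heights}\label{s:geom}

\subsection{Fibers of Eisenstein series}\label{ss:fibers}
Let $P$ be a parabolic with Levi $M$, and let $\mc G\in\Bas(\Par_M)^\chi$. Put $\mc N=A^+\otimes_{A^0}\mc G$, and view it as a $\wh P$-equivariant perfect complex on $Y_G$. It defines a perfect complex $\mc K$ on $\wh G\times^{\wh P}Y_G\simeq\wh G/\wh P\times Y_G$, whose pushforward to $Y_G$ underlies $\Eis_P\mc G$.

Let $(x,\lambda)$ be a graded point of $\Par_G$; in this subsection $\lambda$ is unrelated to $P$. Let $\mc K_x$ be the restriction of $\mc K$ to $(\wh G/\wh P)_k\times\{x\}$. Base change gives
\begin{equation}\label{eq:fiber}
\Eis_P\mc G\otimes_Rk(x)\simeq\Gamma\bigl((\wh G/\wh P)_k,\mc K_x\bigr).
\end{equation}
If $y=g\wh P$ is fixed by $\lambda$, then $g^{-1}\lambda g$ is a cocharacter of $\wh P_k$, and we may pair it with $\ov\chi$.

\begin{proposition}\label{prop:geom}
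For every $\lambda$-fixed point $y=g\wh P$,
\[
\tp(\mc K_x\otimes k(y))-n(T_y(\wh G/\wh P))-n(E_{G,x})\le\langle g^{-1}\lambda g,\ov\chi\rangle.
\]
\end{proposition}

\begin{proof}
After conjugating $(x,\lambda)$, we may assume $g=1$. Then $\lambda$ lies in $\wh P_k$, the tangent space is $\mf g/\mf p$, and the fiber is $\mc N\otimes_Rk(x)$. This fiber vanishes unless $x\in Z_P(k)$, which we now assume. Let $(\bar x,\bar\lambda)$ be the induced graded point of $\Par_M$. All bundles below are taken at $x$.

First, $R^+\otimes_Rk(x)$ has homology $\bigwedge^\bullet N^\vee$. By Lemma \ref{lem:attract}(2), this gives
\[
\tp(\mc N\otimes_Rk(x))\le\tp(\mc N\otimes_{R^+}k(x))+n(\mf g/\mf p)+n(E_G)-n(E_P).
\]

Second, Lemma \ref{lem:attract}(4) gives
\[
\mc N\otimes_{R^+}k(x)\simeq\bigl(\mc G\otimes_{R^0}k(\bar x)\bigr)\otimes_{\mc O(C^\flat)}\mc O(S_P).
\]
The factor in parentheses is a module over $k(x)\otimes_{\mc O(C_P)}\mc O(C^\flat)$, a ring with $\pi_0=k$. Filter it by its cohomology groups. Since $k(x)\otimes_{\mc O(C^\flat)}\mc O(S_P)$ has homology $\bigwedge^\bullet\ker(E_P\to E_M)^\vee$, we obtain
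\[
\tp(\mc N\otimes_{R^+}k(x))\le\tp(\mc G\otimes_{R^0}k(\bar x))+n(E_P)-n(E_M).
\]

Adding the two inequalities bounds the left-hand side of the proposition by $h(\mc G;\bar x,\bar\lambda)$. This is at most $\langle\lambda,\ov\chi\rangle$ by Corollary \ref{cor:basic} for $M$.
\end{proof}

\begin{corollary}\label{cor:bound}
Suppose that $\ov\chi$ is dominant. Then every $b'\in\Exp(\Eis_P\mc G)$ satisfies $\nu_{b'}\le\ov\chi$. In particular, for $\mc G\in\Bas_b$, all exponents of $i_{b\sharp}\mc G$ and of $i_{b!}\mc G$ are $\le b$.
\end{corollary}

\begin{proof}
We may choose the representative $g$ of $y$ so that $g^{-1}\lambda g$ lies in $\wh T_k$. It is then $W$-conjugate to $\lambda^\dom$, so its pairing with $\ov\chi$ is at most $\langle\lambda^\dom,\ov\chi\rangle$. By \eqref{eq:fiber}, Lemma \ref{lem:flag} and Proposition \ref{prop:geom}, we get $h(\Eis_P\mc G;x,\lambda)\le\langle\lambda^\dom,\ov\chi\rangle$. Now apply Proposition \ref{prop:criterion}. For the last assertion, the Kottwitz invariants agree because central weights are preserved.
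\end{proof}

\subsection{The leading constant term}

\begin{proposition}\label{prop:leading}
Let $\mc G\in\Bas_b$.
\begin{enumerate}
\item The unit $\mc G\to\CT_b\,i_{b\sharp}\mc G$ is an isomorphism.
\item There is a natural isomorphism $\CT_b\,i_{b!}\mc G\simeq\mc G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $P=P_b$. Choose $\lambda\in X_*(\wh T)^\Gamma$ with $\wh P_\lambda=\wh P$, and put $m=\langle\lambda,\nu_b\rangle$. The sheaf $\mc G$ is concentrated in $\lambda$-weight $m$. It suffices to compute the weight $m$ part of each constant term.

Let $e$ be the base point of $\wh G/\wh P$ or of $\wh G/\wh P^\op$. We claim that for a $\lambda$-fixed point $y\ne e$, represented by $g$,
\begin{equation}\label{eq:strict}
\langle g^{-1}\lambda g,\nu_b\rangle<m.
\end{equation}
Choose $g$ so that $g^{-1}\lambda g=w\lambda$ with $w\in W$. The difference $\lambda-w\lambda$ is a sum of positive coroots. If \eqref{eq:strict} fails, strict dominance forces these to be coroots of $\wh M$, so the difference is orthogonal to $\lambda$. As $|w\lambda|=|\lambda|$, we get $w\lambda=\lambda$. Then $g\in\wh M$ and $y=e$, which proves the claim.

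(1) Let $\mc N=\qq^*\mc G$. By Lemma \ref{lem:attract}(1), it has weights $\le m$, and its weight $m$ part is $\mc G$. The unit factors as
\[
\mc G\to\qq_*\mc N\to\qq_*j^!j_*\mc N\to\qq_*j^!\pi^!\pi_*j_*\mc N.
\]
We show that each arrow is an isomorphism in weights $\ge m$. For the first arrow this is Lemma \ref{lem:U}. For the other two, the same lemma allows us to omit $\qq_*$.

For the second arrow, consider the composite $\mc N\to j^!j_*\mc N\to\Hom_R(R^+,\mc N)$. Its cone is an iterated extension of the modules $\mc N\otimes\bigwedge^aN[-a]$ with $a\ge1$, and these have weights $<m$ by Lemma \ref{lem:attract}(2). So the composite is an isomorphism in weights $\ge m$, and its target has weights $\le m$. By Proposition \ref{prop:J}(2), twisted by $\delta^{-1}$, the map $j^!j_*\mc N\to\Hom_R(R^+,\mc N)$ is an isomorphism in weights $\ge m$ as well. Hence so is the second arrow.

For the third arrow, recall that the unit of $(\pi_*,\pi^!)$ is given by the diagonal of $\pi$. Concretely, it is obtained from $\mc{H}om(\mc O_e,\mc K)\to\mc K$ by pushing forward along $\wh G/\wh P$ and tensoring with $\delta$. The cone of the third arrow is therefore $J(\mc C)$, where $\mc C$ is the $\wh P$-equivariant coherent $A$-module
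\[
\mc C=\Gamma\bigl(\wh G/\wh P,\mc{H}om(\mc I_e,\mc K)\bigr)
\]
and $\mc I_e$ is the ideal of $e$. Let $x$ be a geometric point of $Z_M$. We bound $h(\mc C;x,\lambda)$ by Lemma \ref{lem:flag} and Proposition \ref{prop:geom}. A fixed point $y\ne e$ contributes less than $m$, by \eqref{eq:strict}. The derived dual of $\mc I_e$ has a fiber at $e$ with the weights of $\bigwedge^{\ge1}(\mf g/\mf p)$, which are negative. So $e$ also contributes less than $m$. Proposition \ref{prop:J}(1) now gives $\tp J(\mc C)<m$.

(2) Apply the construction of \S\ref{ss:fibers} to $P^\op$, so that now $\mc N=A^-\otimes_{A^0}\mc G$. The functor $J$ and the twist $\delta$ still refer to $P$. Evaluation at $e$ is an $\wh M$-equivariant map $i_{b!}\mc G\to\mc N$ of $A$-modules, with fiber $\Gamma(\wh G/\wh P^\op,\mc I_e\otimes\mc K)$. The fiber of $\mc I_e$ at $e$ has the weights of $\bigwedge^{\ge1}\mf u^\vee$, which are negative. As in (1), it follows that $J(i_{b!}\mc G)\to J(\mc N)$ is an isomorphism in weights $\ge m$.

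It remains to compute $J(\mc N)$. Let $f\colon Z_{P^\op}\to Z_M$ be the projection and $t$ its natural section. By \eqref{eq:omega}, we have $\omega_f\simeq\mc O\otimes\delta$, equivariantly for $\wh M$. Lemma \ref{lem:attract}(5) then gives
\[
J(\mc N)\simeq\Hom_{A^-}(A^0,\mc N)\otimes\delta\simeq t^!f^!\mc G\simeq\mc G.
\]
Thus $J(i_{b!}\mc G)$ has weights $\le m$, and its weight $m$ part is $\mc G$. Lemma \ref{lem:U} finishes the proof.
\end{proof}

\section{Semiorthogonal decompositions}\label{s:SOD}

\subsection{Decomposition of all coherent sheaves}

\begin{lemma}\label{lem:extremal}
Let $\mc F\in\Coh(\Par_G)$, and let $b\in\Exp(\mc F)$ be an exponent with $|\nu_b|$ maximal. Then $\CT_b\mc F\in\Bas_b$.
\end{lemma}

\begin{proof}
The sheaf $\CT_b\mc F$ is coherent by Theorem \ref{thm:C}. Suppose that it is not basic. By Lemma \ref{lem:formal}(1), there are a standard parabolic $P\subsetneq P_b$ and a weight $\chi$ with $\CT_P^\chi\mc F\ne0$ and $\ov\chi=\nu_b+\eta$. Here $\eta$ is nonzero, is dominant for $\wh M_b$, and lies in the span of the roots of $\wh M_b$. In particular, $\eta$ is orthogonal to $\nu_b$. By \eqref{eq:exp}, there is $b'\in\Exp(\mc F)$ with $\ov\chi\le\nu_{b'}$.

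Since $\chi_b$ is strictly $P_b$-dominant, the vector $u=\nu_b+\epsilon\eta$ is dominant for some $0<\epsilon\le1$. Therefore
\[
|\nu_{b'}|\,|u|\ge(\nu_{b'},u)\ge(\ov\chi,u)=|\nu_b|^2+\epsilon|\eta|^2\ge|u|^2.
\]
This gives $|\nu_{b'}|\ge|u|>|\nu_b|$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:generate}
Let $\mc F\in\Coh(\Par_G)$, and let $\Omega$ be the set of elements of $B(G)$ that are $\le$ some exponent of $\mc F$. Then $\mc F$ is a finite iterated extension of objects $i_{b\sharp}\mc G$ with $b\in\Omega$.
\end{proposition}

\begin{proof}
The set $\Omega$ is finite by Theorem \ref{thm:C} and Lemma \ref{lem:Langlands}(3). We induct on its size. If it is empty, then $\mc F=0$. Otherwise choose $b$ as in Lemma \ref{lem:extremal}; it is a maximal element of $\Omega$. Let $\mc F'$ be the cone of the counit
\[
i_{b\sharp}\CT_b\mc F\to\mc F.
\]
By Proposition \ref{prop:leading}(1) and the triangle identity, $\CT_b$ takes the counit to an isomorphism. Thus $\CT_b\mc F'=0$. Together with Corollary \ref{cor:bound}, this shows that $\Exp(\mc F')$ lies in the downward closed set $\Omega\setminus\{b\}$. The induction hypothesis applies to $\mc F'$.
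\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The functor $i_{b\sharp}$ is fully faithful by Proposition \ref{prop:leading}(1). By adjunction, $\Hom(i_{b\sharp}\mc G,\mc F)\ne0$ implies $b\in\Exp(\mc F)$. So (2) follows from Corollary \ref{cor:bound} and Proposition \ref{prop:generate}.

Let $w_0\in W$ be the longest element. Let $b\mapsto b^*$ be the order-preserving involution of $B(G)$ with $\nu_{b^*}=-w_0\nu_b$ and $\kappa(b^*)=-\kappa(b)$. The Tits lift of $w_0$ is fixed by $\Gamma$, and it conjugates the pair $(\wh P_b,-\chi_b)$ to $(\wh P_{b^*}^\op,\chi_{b^*})$. By Lemma \ref{lem:formal}(2) and Corollary \ref{cor:basic}, the functor $\mathbb D\circ i_{b\sharp}$ is therefore the composite of an anti-equivalence from $\Bas_b$ to $\Bas_{b^*}$ with $i_{b^*!}$. This proves (3) and the rest of (1).

Finally, suppose that $\Hom(i_{b\sharp}\mc G,i_{b'!}\mc G')\ne0$. Corollary \ref{cor:bound} gives $b\le b'$. After applying $\mathbb D$, it also gives $b'^*\le b^*$. Hence $b=b'$. The isomorphism in (4) follows from Proposition \ref{prop:leading}(2) by adjunction.
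\end{proof}

\subsection{Nilpotent singular support}
We recall the cohomology operators of Gulliksen \cite{Gul} in a form that makes their functoriality visible. The ring $D_K=\mc O(S_K)\otimes_{\mc O(C_K)}\mc O(S_K)$ has $\pi_0=\mc O(S_K)$ and $\pi_1=E_K^\vee$. Its truncation $\tau_{\le1}D_K$ thus defines a map of $D_K$-modules $\mc O(S_K)\to E_K^\vee[2]$.

Let $\mc F$ be a quasi-coherent complex on $Z_K$. Tensoring this map over $D_K$ with $\mc F\otimes_{\mc O(C_K)}\mc O(S_K)$ gives a natural map $\mc F\to\mc F\otimes E_K^\vee[2]$. Contracting with the $\Pi$-average of an element $\xi\in\mf k$ gives
\[
\xi_{\mc F}\colon\mc F\to\mc F[2].
\]
These operators commute by naturality, so they define an action of $\Sym\mf k$.

The construction is natural in the diagram $Y_K\to C_K\leftarrow S_K$ and in the base ring. In particular, it is compatible with conjugation by $K$. Moreover, let $f\colon Z_K\to Z_{K'}$ be induced by a homomorphism taking $\xi$ to $\xi'$. Then
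\begin{equation}\label{eq:operators}
\xi_{f^*\mc F'}=f^*\xi'_{\mc F'},\qquad f_*\xi_{\mc F}=\xi'_{f_*\mc F},\qquad\xi_{f^!\mc F'}=f^!\xi'_{\mc F'}.
\end{equation}
In the last formula $f$ is a closed immersion, and the formula follows from the middle one by adjunction.

By Seshadri's theorem \cite{Ses}, the homogeneous invariants of positive degree in $(\Sym\mf g)^{\wh G}$ cut out the nilpotent cone of $\mf g^\vee$. This is the set of geometric points whose orbit closure contains $0$. A complex on $Z_G$ has \emph{nilpotent singular support} if each of these invariants acts nilpotently on it. For coherent sheaves on $\Par_G$, this is the condition of \cite[\S VIII.2]{FS}. Such complexes form a thick subcategory.

In characteristic $0$, the next lemma is an instance of the functoriality of singular support \cite{AG}.

\begin{lemma}\label{lem:Nilp}
For every parabolic $P$, the functors $\Eis_P$ and $\CT_P^\chi$ preserve $\Coh_\Nilp$.
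\end{lemma}

\begin{proof}
Write $\wh P=\wh P_\lambda$. Let $\phi\in(\Sym\mf g)^{\wh G}$ be homogeneous of positive degree, and let $\phi_M\in(\Sym\mf m)^{\wh M}$ be its restriction to $\mf m^\vee=(\mf g^\vee)^\lambda$. Since $\phi$ has $\lambda$-weight $0$, the difference $\phi-\phi_M$ lies in $\mf u\cdot\Sym\mf g$.

Let $\mc G\in\Coh_\Nilp(\Par_M)$, and regard $\mc N=A^+\otimes_{A^0}\mc G$ as an $A$-module. By \eqref{eq:operators}, the subspace $\mf u$ acts on $\mc N$ by zero, and $\mf m$ acts through $\mc G$. So $\phi$ acts on $\mc N$ as $\phi_M$ does, that is, nilpotently. Cover $\wh G/\wh P$ by finitely many affine opens that admit sections to $\wh G$. The \v Cech complex exhibits $\Eis_P\mc G$ as a finite iterated extension of shifts of translates of $\mc N\otimes_\Lambda\mc O(V)$ by elements of $\wh G(V)$, with $V$ affine. As $\phi$ is invariant, it acts nilpotently on each translate. This proves the claim for $\Eis_P$.

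Now let $\mc F\in\Coh_\Nilp(\Par_G)$. The algebra $\Sym\mf g$ acts on $J(\mc F)$ through $\mc F$, and an element of weight $a$ raises weights by $a$. By \eqref{eq:operators}, the subspace $\mf m$ acts on each weight space $J(\mc F)_w$ by the operators attached to its structure of $A^0$-module. The weights of $J(\mc F)$ are bounded above, so a sufficiently high power of $\mf u$ kills $J(\mc F)_w$. Therefore $\phi-\phi_M$ acts nilpotently on $J(\mc F)_w$. Since $\phi$ acts nilpotently, so does $\phi_M$.

We claim that the elements $\phi_M$ cut out the nilpotent cone of $\mf m^\vee$. Let $\zeta\in\mf m^\vee_k$ be nonzero and nilpotent for $\wh G$. By \cite{Kem}, there is a parabolic subgroup of $\wh G_k$ that contains the reduced stabilizer of $\zeta$, each of whose maximal tori contains a cocharacter contracting $\zeta$ to $0$. Choose such a torus containing the image of $\lambda$. It lies in $\wh M_k$, so $\zeta$ is nilpotent for $\wh M$. This proves the claim.

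Hence every $J(\mc F)_w$ has nilpotent singular support on $Z_M$. By Lemma \ref{lem:U}, so does $\CT_P^\chi\mc F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) Fix one of the two decompositions. By Lemma \ref{lem:Nilp}, it suffices to show that the components $\mc G_b\in\Bas_b$ of a sheaf $\mc F\in\Coh_\Nilp(\Par_G)$ have nilpotent singular support. Let $b$ be maximal among the indices with $\mc G_b\ne0$. By Corollary \ref{cor:bound} and Proposition \ref{prop:leading}, we have $\mc G_b\simeq\CT_b\mc F$. By Lemma \ref{lem:Nilp}, both $\mc G_b$ and its Eisenstein series have nilpotent singular support. As $b$ is maximal, this Eisenstein series fits into an exact triangle with $\mc F$ and an object having the remaining components. We conclude by induction on the number of components.

(2) The ring $\Lambda$ has finite global dimension, so $-\otimes_\Lambda\Lambda'$ preserves coherence. It commutes with Eisenstein series and does not change heights. By Corollary \ref{cor:basic}, it maps each piece of either decomposition into the corresponding piece over $\Lambda'$. It therefore commutes with taking components.
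\end{proof}

\subsection{Some consequences}
For $\mc F\in\Coh(\Par_G)$, let $i_b^*\mc F\in\Bas_b$ be its $b$-th component in the decomposition by the functors $i_{b!}$. These components behave like stalks on $\Bun_G$.

\begin{corollary}
The functor $i_b^*$ is right adjoint to $i_{b\sharp}$. It preserves nilpotent singular support and commutes with change of coefficients. The functors $i_b^*$ are jointly conservative, and only finitely many of them are nonzero on a given sheaf.
\end{corollary}

\begin{proof}
The adjunction follows from Theorem \ref{thm:A}(3),(4). The other assertions restate Theorem \ref{thm:A}(3) and Theorem \ref{thm:B}.
\end{proof}

Under \eqref{eq:FS}, tensoring with a representation of $\wh G$ should correspond to a Hecke operator. The next statement is the spectral counterpart of Mazur's inequality.

\begin{corollary}
Let $\mu\in X^*(\wh T)$ be dominant, with $\Gamma$-average $\mu^\diamond$. Let $V$ be a representation of $\wh G$ on a finite projective $\Lambda$-module, all of whose weights are $\le\mu$. If $\mc G\in\Bas_b$ and $i_{b'}^*(V\otimes i_{b!}\mc G)\ne0$, then $\nu_{b'}\le\nu_b+\mu^\diamond$.
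\end{corollary}

\begin{proof}
By adjunction, $b'$ is an exponent of $V\otimes i_{b!}\mc G$. Tensoring with $V$ raises the height at $(x,\lambda)$ by at most $\langle\lambda^\dom,\mu\rangle=\langle\lambda^\dom,\mu^\diamond\rangle$. Apply Corollary \ref{cor:bound} and Proposition \ref{prop:criterion}.
\end{proof}

\end{document}
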